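# Quasiperiodic vortex patches along the global Burbea branches

Claude

*Autonomous unpublished manuscript*

## Preface

For each $m\ge2$, a global curve of rigidly rotating, $m$-fold symmetric vortex patches of the planar Euler equations bifurcates from the disk. For $m=2$ these are Kirchhoff's ellipses, near which Berti, Hassainia and Masmoudi constructed quasiperiodic patches. For $m\ge3$, neither the patches nor their frequencies of vibration are known in closed form.

We prove that, for every $m$, almost every patch on the entire curve is a limit of analytic quasiperiodic patches with any prescribed number of frequencies. The rotating patch need not be close to the disk and need not be stable. The quasiperiodic solutions can either keep or break its symmetry.

## 1. Introduction

A vortex patch is a solution of the Euler equations in $\mathbb R^2=\mathbb C$ whose vorticity is the indicator function of a bounded domain $D(t)$. Let $Z(t,\cdot):\mathbb T\to\partial D(t)$ be a counterclockwise parametrization that follows the particles. The motion is governed by

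$$
\partial_tZ=U[Z]:=K_Z\partial_\theta Z,\qquad K_zf(\theta):=-\frac1{4\pi}\int_{\mathbb T}\log|z(\theta)-z(\eta)|^2f(\eta)\,d\eta; \tag{1.1}
$$

see [17, Chapter 8]. A patch of the form $D(t)=e^{i\Omega t}D$ is called a *V-state*.

### 1.1. Motivation of the problem: From Kirchhoff to Burbea

The linearization of (1.1) at a V-state has infinitely many oscillating modes. The question is whether their superpositions survive in the nonlinear equation. This is a small divisor problem, and (1.1) has no parameter with which to avoid resonances. At the disk, all the frequencies $(j-1)/2$ are commensurable.

One can try to use the amplitude of the V-state as the parameter. However, the $j$-th frequency is an affine function of $j$ up to an exponentially small correction. Non-resonance depends entirely on these corrections. For ellipses they are given by Love's explicit formula. For $m\ge3$ they have to be found without a formula for the underlying solution.

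### 1.2. Overview of related works

**V-states.** The $m$-fold V-states were computed by Deem–Zabusky [7] and constructed near the disk by Burbea [3]. Their regularity was studied by Hmidi–Mateu–Verdera [14] and Castro–Córdoba–Gómez-Serrano [4], and their stability at small amplitude by Choi–Jeong [6], among others. Hassainia–Masmoudi–Wheeler [12] continued the branches globally.

**Non-rigid recurrent patches.** Quasiperiodic Euler patches are known near ellipses (Berti–Hassainia–Masmoudi [2]), near annuli (Hassainia–Hmidi–Roulley [11]), and near circular patches in a circular container (Hassainia–Roulley [13]). Time-periodic patches are known near leapfrogging point vortices [10] and near widely separated translating dipoles [8]. In all these works the reference motion is explicit or close to an explicit one. To our knowledge, no non-rigid periodic or quasiperiodic patches had been shown to bifurcate from a Burbea branch with $m\ge3$, even at small amplitude.

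**Methods.** The use of amplitudes in place of external parameters in KAM theory for PDEs goes back to Kuksin–Pöschel [16]. Gómez-Serrano–Ionescu–Park [9] applied it to generalized SQG patches. They choose the excited modes so that dominant asymptotic terms decide non-resonance, a device also used in Section 5. Taylor expansions of the frequencies at small traveling waves of the Burgers–Hilbert equation appear in Castro–Córdoba–Zheng [5]. Our iteration is a Newton scheme with counterterms for a reversible system, after Moser [18] and Sevryuk [20]. The measure estimate follows the degenerate KAM theory of Rüssmann [19] and Bambusi–Berti–Magistrelli [1].

### 1.3. Main result

We use the following description of the branches.

**Theorem 1.1** ([12, Theorems 1.1 and 4.6, Section 2.2]). *Let $m\ge2$ and $0<\beta<1$. There is a continuous curve $[0,\infty)\ni s\mapsto(\phi_s,\Omega_s)\in C^{3+\beta}(\mathbb T)\times\mathbb R$, where $\phi_s$ parametrizes the boundary of a V-state $D_s$ of angular velocity $\Omega_s$, with the following properties.*

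1. *$\phi_0(t)=e^{it}$ and $\Omega_0=\frac{m-1}{2m}$. Also $\phi_s(-t)=\overline{\phi_s(t)}$ and $\phi_s(t+\frac{2\pi}m)=e^{2\pi i/m}\phi_s(t)$.*
2. *For $s>0$, $\partial D_s$ is an analytic polar graph whose radius is strictly decreasing on $(0,\pi/m)$.*
3. *The velocity in the rotating frame does not vanish on $\partial D_s$. The minimum of its angular component tends to zero as $s\to\infty$.*
4. *Near each of its points, the curve has a real-analytic parametrization.*

In local statements, $s$ denotes such an analytic parameter. "Almost every $s$" means outside a set that is null in each of these parameters.

**Definition 1.2.** A patch is *quasiperiodic with $\nu$ frequencies* if $D(t)=e^{i\Omega t}\mathsf D(\omega t)$, where:

- $\omega\in\mathbb R^\nu$ has rationally independent components;
- $\mathsf D$ is a continuous injective family of domains indexed by $\mathbb T^\nu$;
- the map $(\gamma,\varphi)\mapsto e^{i\gamma}\mathsf D(\varphi)$ is locally injective.

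Such a patch is not steady in any rotating frame. It is *linearly stable* if smooth solutions of the linearized equation stay bounded in every Sobolev norm, modulo the $\nu+1$ directions generated by phase shifts and rotations.

**Theorem 1.3.** *Let $m\ge2$. For almost every $s>0$ and every $\nu\ge1$, the V-state $D_s$ is a limit of quasiperiodic patches with $\nu$ frequencies. Their boundaries are analytic and converge to $\partial D_s$ in an analytic norm. Moreover:*

1. *They can be chosen $m$-fold symmetric, exciting at first order any prescribed $\nu$ of the $m$-fold symmetric oscillating modes of $D_s$.*
2. *They can instead be chosen so that no nontrivial rotation about the origin preserves them.*
3. *If $s$ is small, the patches in (2) are linearly stable, and those in (1) are linearly stable under $m$-fold symmetric perturbations.*

A quantitative version is Theorem 6.1.

**Remark 1.4.** The case $m\ge3$ is the new one. At large amplitude the linearized operator may have non-real frequencies. These are allowed as normal modes.

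**Remark 1.5.** In the symmetry-breaking case we excite arbitrary finite subsets of an explicit arithmetic progression of high modes. We do not treat every set of non-symmetric modes.

### 1.4. Strategy of the proof and the structure of the paper

We parametrize the boundary by travel time, so that the particles rotate uniformly in the parameter at some rate $c$. The linearized operator is then diagonal up to an analytic kernel, both at the V-states and at every approximate solution (Sections 2 and 3).

The main step is in Section 4. Let $a$ be the amplitude of a small V-state. We show that for *every* $j\ge2m$,

$$
\lambda_j=cj-\tfrac12-\kappa_j\,a^{2\lceil j/(m-1)\rceil}+\text{higher order terms},
$$

with an explicit $\kappa_j>0$. A bound on the Fourier support of the Taylor coefficients reduces this computation, of unbounded order, to the curve $e^{i\theta}+ae^{i(1-m)\theta}$.

In Section 5 we deduce that no resonance holds identically near the disk. Analytic continuation carries this property along the whole branch. Sections 6 and 7 contain a self-contained KAM construction, and Section 8 concludes the proofs.

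## 2. Preliminaries and notations

### 2.1. Basic notations

A prime denotes $\partial_\theta$. We write
$$z\wedge w=\operatorname{Im}(\bar zw),\qquad \mathbf e_j=e^{ij\theta},\qquad \zeta=e^{i\theta},\qquad \xi=e^{i\eta},\qquad D_\theta=-i\partial_\theta .$$
Curves are regarded as $\mathbb R^2$-valued. To complexify one means to complexify its two components, extending $iz$, $\bar z$ and $\wedge$ linearly or bilinearly. A holomorphic function of $s$ is called *real* if it is real for real $s$.

Let $\mathcal Sf(\varphi,\theta)=f(-\varphi,-\theta)$. A scalar function is *even* or *odd* if $\mathcal Sf=f$ or $\mathcal Sf=-f$. A vector function is *reversible* or *anti-reversible* if $\mathcal Sh=\bar h$ or $\mathcal Sh=-\bar h$.

### 2.2. Function spaces and norms

On any torus, $\mathcal A_\sigma$ is the Banach algebra with norm $\|f\|_\sigma=\sum_k|f_k|e^{\sigma|k|}$, where $|k|$ is the $\ell^1$ norm. In $\mathcal A^r_\sigma$ we also include the derivatives up to order $r$. If $f_{>N}$ is the part of $f$ with $|k|>N$, then

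$$
\|\partial f\|_{\sigma-d}\le d^{-1}\|f\|_\sigma,\qquad \|f_{>N}\|_{\sigma-d}\le e^{-Nd}\|f\|_\sigma. \tag{2.1}
$$

We denote by $\mathcal K_\sigma$ the space of $\varphi$-dependent operators $R\mathbf e_k=\sum_{l,j} R_{jk}(l)e^{il\cdot\varphi}\mathbf e_j$ with
$$\|R\|_\sigma=\sum_{l,j,k}|R_{jk}(l)|e^{\sigma(|l|+|j|+|k|)}<\infty .$$
These are the integral operators in $\theta$ with kernel in $\mathcal A_\sigma$. They form a Banach algebra, satisfy $\|Rf\|_\sigma\le\|R\|_\sigma\|f\|_\sigma$, and obey (2.1).

### 2.3. The contour dynamics operator

The function $Z(t,\theta)=e^{i\Omega t}z(\omega t,\theta+ct)$ solves (1.1) if

$$
F(z,\omega,c,\Omega):=\mathcal Dz+i\Omega z-U[z]=0,\qquad \mathcal D:=\omega\cdot\partial_\varphi+c\,\partial_\theta. \tag{2.2}
$$

The map $F$ sends reversible functions to anti-reversible ones. Put
$$Q_z=\frac{z(\theta)-z(\eta)}{\zeta-\xi},\qquad G_z=\log|Q_z|^2=\sum_{j,k}G_{j,k}\zeta^j\xi^k .$$
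With the convention that $|D_\theta|^{-1}$ annihilates constants,

$$
K_zf=\frac12|D_\theta|^{-1}f-\frac1{4\pi}\int_{\mathbb T}G_z(\cdot,\eta)f(\eta)\,d\eta. \tag{2.3}
$$

**Lemma 2.1.** *Let $z_*(\theta)$ be an analytic embedding. For all small $\sigma\ge0$, the maps $z\mapsto G_z,\ U[z],\ U[z]'\in\mathcal A_\sigma$ are holomorphic and bounded on a complex ball about $z_*$ in $\mathcal A^1_\sigma$. The same holds for $z\mapsto\partial_\theta G_z$ on a ball in $\mathcal A^2_\sigma$. The radii and bounds are uniform in $\sigma$, and $z$ may depend on $\varphi$.*

*Proof.* For $j\ge1$,

$$
\frac{\zeta^j-\xi^j}{\zeta-\xi}=\sum_{p=0}^{j-1}\zeta^p\xi^{j-1-p},\qquad 
\frac{\zeta^{-j}-\xi^{-j}}{\zeta-\xi}=-\sum_{p=1}^{j}\zeta^{-p}\xi^{p-j-1}. \tag{2.4}
$$

Hence $z\mapsto Q_z$ is bounded from $\mathcal A^{r+1}_\sigma$ to $\mathcal A^r_\sigma$. The function $Q_{z_*}$ is analytic and has no zeros. We can therefore expand $Q_z^{-1}$ and $G_z$ in powers of $(Q_z-Q_{z_*})/Q_{z_*}$ and its conjugate. This proves the assertions for $G_z$, $\partial_\theta G_z$ and $U[z]$. Finally,
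$$
U[z]'=-\frac1{2\pi}\,\mathrm{p.v.}\!\int_{\mathbb T}\operatorname{Re}\Big(\frac{z'(\theta)}{Q_z\,(\zeta-\xi)}\Big)z'(\eta)\,d\eta .
$$
Since $\mathrm{p.v.}\int \xi^k(\zeta-\xi)^{-1}d\eta=\pm\pi\zeta^{k-1}$, the singular integral is bounded from $\mathcal A_\sigma$ in $(\varphi,\theta,\eta)$ to $\mathcal A_\sigma$ in $(\varphi,\theta)$. ∎

**Lemma 2.2.** *Let $L=\mathcal D-\partial_\theta K_z$. At any smooth family of counterclockwise embeddings $z$,*

$$
d_zF[h]\wedge z'=L(h\wedge z')-h\wedge F'. \tag{2.5}
$$

*For scalar functions $\beta$,*

$$
\begin{aligned}
d_zF[\beta z']&=(\mathcal D\beta)z'+\beta F',\\
d_zF[\beta\, iz]&=(\mathcal D\beta)iz+\beta\, iF,\\
d_zF[\beta\,\partial_{\varphi_\alpha}z]&=(\mathcal D\beta)\partial_{\varphi_\alpha}z+\beta\,\partial_{\varphi_\alpha}F,
\end{aligned}\tag{2.6}
$$

*where in the last two identities $\beta$ depends only on $\varphi$.*

*Proof.* The identities (2.6) express the covariance of $U$ under reparametrizations, rotations and shifts of $\varphi$.

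For (2.5), put $\rho=h\wedge z'$ and $\psi=\frac1{2\pi}\log|\cdot|*1_D$, so that $U=i\nabla\psi\circ z$. Then $U\wedge z'=-(\psi\circ z)'$. The variation of $\psi\circ z$, due to the motion of the point and of the domain, is $-U\wedge h-K_z\rho$. Therefore
$$dU[h]\wedge z'=U'\wedge h+\partial_\theta K_z\rho .$$
On the other hand, $\mathcal Dz'=F'-i\Omega z'+U'$ gives
$$\mathcal D\rho=(\mathcal Dh+i\Omega h)\wedge z'-U'\wedge h+h\wedge F' .$$
Combining the two identities proves (2.5). ∎

We also use the normal vector $\mathbf n=-iz'/|z'|^2$. It satisfies

$$
\mathbf n\wedge z'=1,\qquad w=(w\wedge z')\,\mathbf n+(\mathbf n\wedge w)\,z'\quad\text{for every }w. \tag{2.7}
$$

## 3. The linearized operator along the branch

### 3.1. Parametrization by travel time

In the rotating frame, particles go around $\partial D_s$ with some period $2\pi/c_s$. Let $t\mapsto z_s(c_st)$ be the trajectory that starts on the positive real axis. Then $z_s$ is a $\varphi$-independent solution of (2.2). It is analytic, because the boundary and, by Lemma 2.1, the velocity on it are analytic. By symmetry, its Fourier coefficients are real and supported in $1+m\mathbb Z$.

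**Lemma 3.1.** *The map $s\mapsto(z_s,c_s)\in\mathcal A^1_0\times\mathbb R$ is continuous on $[0,\infty)$. Near each $s_0>0$ it is analytic with values in $\mathcal A^2_\sigma\times\mathbb R$, for some $\sigma>0$.*

*Proof.* Write the relative velocity at $\phi_s(t)$ as $V_s(t)\partial_t\phi_s(t)$, with $V_s>0$. By the analyticity of the Cauchy integral in Hölder spaces [12, Section 2.2], $V_s\in C^{2+\beta}$ depends analytically on $(\phi_s,\Omega_s)$. We have
$$c_s=2\pi\Big/\int_{\mathbb T} V_s^{-1},\qquad \vartheta_s(t)=c_s\int_0^tV_s^{-1},\qquad z_s=\phi_s\circ\vartheta_s^{-1}.$$
This gives continuity in $C^2\subset\mathcal A_0^1$. It also shows that $c_s$ and each Fourier coefficient $\frac1{2\pi}\int\phi_se^{-ij\vartheta_s}d\vartheta_s$ of $z_s$ are analytic in $s$.

Put $y=z_s-z_{s_0}$ and $H_s(z)=(U[z]-i\Omega_sz)/c_s$. Then $w=y_{>N}$ solves
$$w=\partial_\theta^{-1}\big(H_s(z_{s_0}+y_{\le N}+w)-H_{s_0}(z_{s_0})\big)_{>N}.$$
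Take $N$ large and then $s$ close to $s_0$. By Lemma 2.1, the right side is a contraction on a ball of fixed radius, both in $\mathcal A^1_0$ and in $\mathcal A^1_\sigma$. Its fixed point in $\mathcal A^1_\sigma$ is analytic in $s$, since $y_{\le N}$ is. By uniqueness in $\mathcal A^1_0$, this fixed point is $y_{>N}$. It remains to decrease $\sigma$. ∎

### 3.2. High frequencies

By (2.3) and (2.5), the linearized equation for $\rho=h\wedge z_s'$ is $\partial_t\rho+iA\rho=0$, where

$$
A=\operatorname{diag}(d_j)+W,\qquad d_j=cj-\tfrac12\operatorname{sgn}j,\qquad W_{jk}=\tfrac j2\,G_{j,-k}. \tag{3.1}
$$

The matrix $A$ is real, anticommutes with $\mathcal S$, and only couples indices that are congruent modulo $m$. By Lemma 2.2, its kernel contains the odd function
$$\chi_0=iz_s\wedge z_s'=-\tfrac12(|z_s|^2)',$$
which is nonzero for $s>0$.

Fix $\mathtt M\in\{1,m\}$. We consider $A$ on $2\pi/\mathtt M$-periodic functions, so all its indices lie in $\mathtt M\mathbb Z$.

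**Lemma 3.2.** *Each $s_0>0$ is the center of a complex disk $\mathcal U$ on which the following holds, for some $N,\sigma,C>0$. The spectrum of $A$ consists of:*

1. *simple eigenvalues $\lambda_j=-\lambda_{-j}$, $|j|>N$, with eigenfunctions $u_j=\mathcal Su_{-j}$, holomorphic in $s$ and satisfying*
$$|\lambda_j-d_j|+\|u_j-\mathbf e_j\|_\sigma\le Ce^{-\sigma|j|};\tag{3.2}$$
2. *the eigenvalues of $A$ on a holomorphically varying spectral subspace of dimension $\#\{j:|j|\le N\}$, on which $\mathcal S$ acts with trace one.*

*The eigenvalues in (1) are real for real $s$.*

*Proof.* We may assume that $W$ is bounded in $\mathcal K_{2\sigma}$ on $\mathcal U$, and that $|c-c_{s_0}|<r:=c_{s_0}/10$. Consecutive values of $|d_j|$ differ by more than $4r$ for large $j$. If $\lambda$ is at distance at least $r$ from all $d_j$, the norm of $(\lambda-d)^{-1}W$ on $\mathcal A_\sigma$ is at most
$$\sum_{j,k}\frac{|W_{jk}|e^{\sigma|j|}}{|\lambda-d_j|}.$$
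This tends to zero uniformly as $|\lambda|\to\infty$. Thus, for large such $\lambda$ and $0\le t\le1$, the resolvent of $d+tW$ exists and has norm at most $2/r$.

Consider the Riesz projections for the circles $|\lambda-d_j|=r$, $|j|>N$, and for one circle centered at $0$ that encloses the remaining $d_j$. We shrink $\mathcal U$ so that the last circle can be fixed. The ranks of these projections are independent of $t$, and so is the trace of $\mathcal S$ on the range of the last one. This gives the decomposition.

Let $\mathsf P_j$ be the projection for the $j$-th circle at $t=1$, and set $u_j=\mathsf P_j\mathbf e_j$. Then
$$u_j-\mathbf e_j=\frac1{2\pi i}\oint\frac{(\lambda-A)^{-1}W\mathbf e_j}{\lambda-d_j}\,d\lambda,\qquad(\lambda_j-d_j)u_j=\mathsf P_jW\mathbf e_j .$$
Now (3.2) follows from $\|W\mathbf e_j\|_\sigma\le Ce^{-\sigma|j|}$. The symmetries of $A$ give the remaining assertions. ∎

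## 4. Expansion of the frequencies near the disk

In this section $\mathtt M=1$. Write each $j\ge1$ uniquely as
$$j=(m-1)n-p,\qquad n=n_j:=\Big\lceil\frac j{m-1}\Big\rceil,\qquad 0\le p\le m-2 .$$
We call $n_j$ the *level* of $\pm j$, and give the index $0$ level $0$.

**Proposition 4.1.** *There is an analytic family of V-states, defined for $|a|<a_0$, with*
$$z=\zeta+a\zeta^{1-m}+O(a^3),\qquad c=\frac1{2m}-\frac{m-1}4a^2+O(a^4).\tag{4.1}$$
*Up to dilation, it contains $z_s$ for all small $s$. For $0<|a|<a_0$, zero is an eigenvalue of $A$ of algebraic multiplicity three. The other eigenvalues $\lambda_j=-\lambda_{-j}$, $j\ne0,\pm m$, are real and simple, and are analytic for $|a|<a_0$. For $j\ge2m$,*

$$
\lambda_j=cj-\frac12-\kappa_ja^{2n}+O_j(a^{2n+1}),\qquad 
\kappa_j=\frac{j(n+p)}{2n^2(n-2)}\binom{n+p-1}{p}^2. \tag{4.2}
$$

Here $n\ge3$. For $m=2$, (4.2) agrees with Love's formula $\lambda_j^2=(cj-\frac12)^2-\frac14a^{2j}$; see [2]. The proof occupies the rest of the section.

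### 4.1. The local branch

Dilations preserve (2.2) and $A$. We may thus take $z=\sum_{j\in1+m\mathbb Z}z_j\zeta^j$ with real coefficients and $z_1=1$. By (2.3), the equation is
$$\Big(cj+\Omega-\frac12\operatorname{sgn}j\Big)z_j+\frac12\sum_kk\,G_{j,-k}z_k=0 .$$
Let $\mathcal Q_j$ be the part of the last term that is at least quadratic in $z-\zeta$. Computing the linear part from (2.4), we obtain

$$
\begin{aligned}
c+\Omega-\tfrac12+\mathcal Q_1&=0,\\
(cj+\Omega-\tfrac12)z_j+\mathcal Q_j&=0\qquad(j>1),\\
(cj+\Omega)z_j+\tfrac12z_{2-j}+\mathcal Q_j&=0\qquad(j<0).
\end{aligned}\tag{4.3}
$$

At $(c,\Omega)=(\frac1{2m},\frac{m-1}{2m})$, the diagonal coefficient is $k/2$ for $j=1+km$ and $(1-k)/2$ for $j=1-km$.

Substitute $z=\zeta+a(\zeta^{1-m}+g)$ with $g_1=g_{1-m}=0$, and divide the equations with $j\neq1$ by $a$. At $a=0$, the derivative with respect to $(g,c,\Omega)$ is block triangular and invertible. The implicit function theorem, applied from $\mathcal A^1_\sigma$ to $\mathcal A_\sigma$ for small $\sigma\ge0$, gives an analytic family. Rotation by $\pi/m$ changes $a$ into $-a$, so $c$ and $\Omega$ are even in $a$.

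Conversely, take a solution close to the bifurcation point in $\mathcal A_0^1\times\mathbb R^2$, and put $a=z_{1-m}$. The equations with $j\ne1,1-m$ give $\|z-\zeta-a\zeta^{1-m}\|_{\mathcal A_0^1}\le Ca^2$. So a non-circular solution belongs to the family. By Lemma 3.1, this applies to $z_s$ for small $s>0$.

### 4.2. Support of the Taylor coefficients

We say that a monomial $a^n\zeta^j\xi^k$ has *charge* $q$ and *bidegree* $(n_+,n_-)\in\mathbb N_0^2$ if
$$n=n_++n_-,\qquad j+k=q+m(n_+-n_-).$$
It is *confined* if, in addition,
$$-(m-1)n_-\le j,\,k\le(m-1)n_+ .$$
Under multiplication, charges and bidegrees add, and confinement is preserved. Conjugation reverses the charge, exchanges $n_+$ and $n_-$, and also preserves confinement.

**Lemma 4.2.** *All monomials in the Taylor series of $z-\zeta$ are confined of charge $1$. All monomials of $Q_z-1$ and $G_z$ are confined of charge $0$.*

*Proof.* By (2.4), a monomial $a^n\zeta^j$ of $z-\zeta$ contributes to $Q_z-1$ monomials of total exponent $j-1$, with both exponents between $0$ and $j$. So the first assertion implies the second, order by order.

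The monomial $a\zeta^{1-m}$ is confined, with bidegree $(0,1)$. Let $n\ge2$ and assume the first assertion at orders less than $n$. A term of order $n$ in $\mathcal Q_j\zeta^j$ is a product of a confined monomial $a^{n'}\zeta^j\xi^{-k}$ and a monomial $a^{n-n'}\xi^k$ of $z(\eta)$. The exponent of $\zeta$ is unchanged and the bidegree does not decrease. Hence this term is confined.

Next, multiplication by $a^2$ adds $(1,1)$ to the bidegree. Since $c$ and $\Omega$ are even in $a$, the second line of (4.3) shows that the term of order $n$ in $z_j\zeta^j$ is confined for $j>1$.

Finally, let $j<1-m$. If $a^n\zeta^{2-j}$ is confined with bidegree $(n_+,n_-)$, then $a^n\zeta^j$ has bidegree $(n_-,n_+)$ and $-j\le(m-1)n_+$. So it is confined too. The third line of (4.3) completes the induction, as $z_1=1$ and $z_{1-m}=a$ have no further terms. ∎

Put
$$B=\sum_{k=1}^{m-1}\zeta^k\xi^{m-k}.$$

**Lemma 4.3.** *The part of $G_z$ with $n_-=0$ is $\log(1-aB)$. Moreover, for $j=(m-1)n-p\ge1$ as above,*

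$$
\sum_kG_{j,k}\xi^k=-\frac1n\binom{n+p-1}{p}a^n\xi^{n+p}+O(a^{n+1}),\qquad G_{j,-j}=O(a^{2n+2}). \tag{4.4}
$$

*Proof.* A monomial of $z-\zeta$ with $n_-=0$ would satisfy $1+mn_+\le(m-1)n_+$, which is impossible. One with $n_+=0$ satisfies $mn_--1\le(m-1)n_-$, and so equals $a\zeta^{1-m}$. Consequently, every monomial of $Q_z-1$ has $n_-\ge1$, and the part of $\overline{Q_z}$ with $n_-=0$ is $1-aB$. This proves the first assertion.

A monomial of $G_z$ containing $\zeta^j$ has $n_+\ge n$. If its order is exactly $n$, it comes from $-a^nB^n/n$. The coefficient of $\zeta^j\xi^{mn-j}$ in $B^n$ counts the ways of distributing the deficit $p\le m-2$ among $n$ factors. It equals $\binom{n+p-1}p$. Since $mn-j=n+p$, this gives the first formula.

By (2.4), each monomial of $Q_z-1$ has either two nonnegative exponents or two negative exponents. Consider a product of such monomials proportional to $\zeta^j\xi^{-j}$. Its factors with negative exponents have total $n_-\ge n$, in order to reach $\xi^{-j}$. There is at least one other factor, and it has $n_-\ge1$. So the product has $n_+=n_-\ge n+1$. This gives the second formula for $\log Q_z$. Conjugating and exchanging $\zeta$ with $\xi$ gives it for $\log\overline{Q_z}$. ∎

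### 4.3. Proof of Proposition 4.1

**The speed $c$.** There is no confined monomial $a^2\zeta^j$ of charge $1$ with $j\neq1$. Thus $z=\zeta+a\zeta^{1-m}+O(a^3)$. Up to $O(a^4)$, we may therefore compute $\mathcal Q$ with the kernel $\log(1-aB)+\log(1-a\bar B)$. The result is
$$\sum_j\mathcal Q_j\zeta^j=\frac{m-1}2a^2\zeta+\frac{(m-1)(m-2)}4a^3\zeta^{m+1}+O(a^4).$$
The equations (4.3) with $j=1,\ 1+m,\ 1-m$ then give
$$c+\Omega=\frac12-\frac{m-1}2a^2+O(a^4),\qquad (1-m)c+\Omega=\frac{(m-1)(m-2)}4a^2+O(a^4).$$
Subtracting proves (4.1).

The proof of Lemma 3.2 also applies to this family at $a=0$, and controls all high eigenvalues on one interval. At $a=0$ we have $W=0$ and $d_j=(j-m)/2m$ for $j>0$. There are three kinds of eigenvalues to perturb, up to sign.

**Simple eigenvalues.** Let $j\ge2m$, and let $A^{(j)}$ be $A$ with its $j$-th row and column removed. The Schur complement formula reads
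$$\lambda_j=d_j+W_{jj}+\sum_{k,k'\ne j}W_{jk}\big[(\lambda_j-A^{(j)})^{-1}\big]_{kk'}W_{k'j}.$$
Here $W_{jk}=\frac j2G_{j,-k}$ and $W_{kj}=\frac k2G_{j,-k}$. By (4.4), $W_{jj}=O(a^{2n+2})$. The row and the column are $O(a^n)$, and their leading terms are supported at $k=-(n+p)$. At $a=0$ we have $d_j-d_{-(n+p)}=(n-2)/2$. This gives (4.2).

**The triple eigenvalue zero**, with indices $0,\pm m$. The perturbed spectral subspace has a one-dimensional odd part. For $a\neq0$ it is spanned by $\chi_0$. The operator $A$ annihilates it and maps the even part into it. Hence $A^2=0$ on this subspace.

**Double eigenvalues**, with indices $2m-k$ and $-k$, where $1\le k\le m-1$. Write $A=A_0+aA_1+a^2A_2+\cdots$, and let $\mathsf P$ project onto these two modes. Since $A_1$ only couples indices that differ by $m$, we have $\mathsf PA_1\mathsf P=0$. By analytic perturbation theory [15, Chapter II, §2], the restriction of $A$ to the perturbed subspace is analytically similar to $\lambda^0+a^2(\mathsf B+O(a))$. Here $\lambda^0=\frac{m-k}{2m}$ and
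$$\mathsf B=\mathsf PA_2\mathsf P+\mathsf PA_1(\lambda^0-A_0)^{-1}A_1\mathsf P .$$

By Lemma 4.3, the diagonal of $W$ is $O(a^4)$, and $G_{2m-k,k}=-\frac{k-1}2a^2+O(a^3)$. The only contribution to the second term comes from $-k\to m-k\to-k$, and equals $-k(m-k)/2$. Together with (4.1), this gives
$$\mathsf B=\frac14\begin{pmatrix}-(m-1)(2m-k)&-(2m-k)(k-1)\\ k(k-1)&(m-1)k-2k(m-k)\end{pmatrix}.$$
The discriminant of its characteristic polynomial is
$$\tfrac14(m-k)^2\big[2m(k-1)+(m-k)^2+(k-1)^2\big]>0 .$$
The two eigenvalues are therefore analytic and real, and they are distinct for small $a\ne0$. ∎

## 5. Analysis of the non-resonance conditions

A finite set $S=\{j_1<\dots<j_\nu\}$ of *tangential sites* is *admissible* in either of two cases:

- **(S1)** $\mathtt M=m$ and $S\subset\{2m,3m,4m,\dots\}$.
- **(S2)** $\mathtt M=1$ and $S\subset\{j\ge j_\star:\ j\equiv1\bmod(m-1)\}$.

The integer $j_\star$ depends only on $m$ and is fixed in the proof of Lemma 5.2. Put
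$$\mathbb J=\mathtt M\mathbb Z\setminus\{0,\pm m\},\qquad\mathcal N=\mathbb J\setminus(S\cup-S),\qquad\lambda_0=0,\qquad\omega_*=(\lambda_{j_1},\dots,\lambda_{j_\nu}).$$
The conditions that we need are:

- **(H1)** The functions $c,\lambda_{j_1},\dots,\lambda_{j_\nu}$ are linearly independent.
- **(H2)** $\omega_*\cdot l+\lambda_j-\lambda_k\not\equiv0$ for $l\in\mathbb Z^\nu$ and $j,k\in\mathcal N\cup\{0\}$ with $(l,j-k)\ne0$.

**Proposition 5.1.** *Every $s_0$ outside a discrete subset of $(0,\infty)$ has a neighborhood with the following properties. Zero is an eigenvalue of $A$ of algebraic multiplicity three, and all other eigenvalues are simple. They can be labeled as analytic functions $\lambda_j=-\lambda_{-j}$, $j\in\mathbb J$, agreeing with those of Lemma 3.2 for large $|j|$, so that (H1) and (H2) hold for every admissible $S$.*

We call such points $s_0$ *regular*.

**Lemma 5.2.** *The functions of $a$ in Proposition 4.1 satisfy (H1) and (H2) for every admissible $S$.*

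*Proof.* Put $r_j=\lambda_j-d_j$. At $a=0$, the function $c-c(0)$ vanishes to order exactly $2$. For $j\ge2m$, the function $r_j$ vanishes to order exactly $2n_j\ge6$. Distinct elements of an admissible set have distinct levels, so (H1) holds.

In case (S1), all multiples of $m$ have distinct levels. Thus the whole family $c,\lambda_{2m},\lambda_{3m},\dots$ is linearly independent, and (H2) follows.

Consider (S2). By (4.2), there is $h_0\ge3$ such that, in each level $n>h_0$, the number $\kappa_j$ more than doubles when $p$ increases by one. The largest value in the level occurs at $p=m-2$, that is, at $j\equiv1\bmod(m-1)$.

Let $V_h$ be the span of $1$, $c$ and the $r_j$ of level at most $h$. This is a finite-dimensional space of analytic germs, so its nonzero elements vanish to bounded order. Choose $h_2\ge h_1\ge h_0$ so that this order is at most $2h_1$ in $V_{h_0}$ and at most $2h_2$ in $V_{h_1}$. Set $j_\star=(m-1)h_2+1$.

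For $l=0$, (H2) follows from Proposition 4.1. Suppose that it fails for some $l\ne0$. We may assume $|j|\le|k|$. Then
$$g:=\sum_\alpha l_\alpha r_{j_\alpha}=r_k-r_j+g_0,\qquad g_0\in\operatorname{span}\{1,c\}.$$
Let $\alpha$ be the first index with $l_\alpha\ne0$, and let $n>h_2$ be the level of $j_\alpha$. Then $g$ vanishes to order exactly $2n$, with leading coefficient of modulus at least $\kappa_{j_\alpha}$.

In particular $g\notin V_{h_1}$, so the level of $k$ exceeds $h_1$. There are two cases.

- If the level of $j$ is at most $h_0$, then $g-r_k\in V_{h_0}$ vanishes to order greater than $2h_1$. So $g=r_k$.
- Otherwise $g_0=O(a^6)$, so $g_0=0$ and $g=r_k-r_j$. Here $j\ne k$. The two leading terms cannot cancel, because the $\kappa$'s in one level are distinct.

In both cases, the leading coefficient of $g$ is a sum of at most two numbers $\pm\kappa_{j'}$, where $j'\neq j_\alpha$ has level $n$. Each has modulus less than $\kappa_{j_\alpha}/2$. This is a contradiction. ∎

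*Proof of Proposition 5.1.* Call an open interval of the branch *good* if the multiplicities are as stated, and if the eigenvalues have a continuous odd labeling, compatible with (3.2), with the following property:

> Every finite linear relation among $c$ and the $\lambda_j$ that holds on a subinterval also holds for the corresponding functions of $a$ in Proposition 4.1.

This notion does not depend on the parametrization. By Lemma 5.2, (H1) and (H2) hold on every good interval.

For small $s>0$, the amplitude $a(s)$ is nonzero and locally analytic, and it tends to zero with $s$. It is therefore not constant on any interval. Hence some interval $(0,s_1)$ is good.

Now let $\mathcal U$ be a disk from Lemma 3.2 whose real part contains a good interval. The characteristic polynomial of the finite block has holomorphic coefficients. By the identity theorem it has the form $\lambda^3\mathsf p(s,\lambda)$, with $\mathsf p$ even in $\lambda$. The product of $\mathsf p(s,0)$ and the discriminant of $\mathsf p$ is nonzero on the good interval. Thus its zero set $\Sigma\subset\mathcal U$ is discrete, and $\mathcal U\setminus\Sigma$ is connected.

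Continue the labeled eigenvalues along a path in $\mathcal U\setminus\Sigma$, from the good interval to any other real interval of $\mathcal U\setminus\Sigma$. A linear relation on the second interval continues back along the same path. So the second interval is good. A finite chain of such neighborhoods covers any compact part of $(0,\infty)$, and the proposition follows. ∎

## 6. The nonlinear functional setting

### 6.1. Statement of the quantitative theorem

Fix an admissible $S$ and a regular point $s_0$ at which

$$
\lambda_{j_\alpha}\in\mathbb R\setminus c\,\mathbb Z,\qquad\alpha=1,\dots,\nu. \tag{6.1}
$$

Simple real eigenvalues of $A$ stay real nearby, so (6.1) persists. By (H1), the requirement $\lambda_{j_\alpha}\notin c\mathbb Z$ excludes only countably many points.

We work on a small complex disk $\mathcal U$ about $s_0$, and write $z_*,c_*,\Omega_*$ for $z_s,c_s,\Omega_s$. From now on, scalar functions are $2\pi/\mathtt M$-periodic in $\theta$. Vector functions satisfy $h(\varphi,\theta+2\pi/\mathtt M)=e^{2\pi i/\mathtt M}h(\varphi,\theta)$. All operations below preserve these conditions.

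Choose holomorphic eigenfunctions $u_j=\mathcal Su_{-j}$, $j\in\mathbb J$, that satisfy (3.2) for large $|j|$. We take their Fourier coefficients real whenever $s$ and $\lambda_j$ are real. The normalization of the $u_{j_\alpha}$ is arbitrary and fixes the relative amplitudes. Put
$$f_\alpha=\tfrac12\big(e^{-i\varphi_\alpha}u_{j_\alpha}+e^{i\varphi_\alpha}u_{-j_\alpha}\big),\qquad\rho_0=\sum_{\alpha=1}^\nu f_\alpha .$$
These functions are real and even, and are annihilated by $L_*=\omega_*\cdot\partial_\varphi+iA$.

At $(z_*,\omega_*,c_*,\Omega_*)$, (2.5) gives $d_zF[\rho_0\mathbf n]=gz_*'$. The function $g$ is even and contains only the harmonics $e^{\pm i\varphi_\alpha}$ in $\varphi$. By (6.1) and (2.6),
$$v_0=\rho_0\mathbf n-(\mathcal D^{-1}g)z_*'$$
is well defined, real and reversible, and satisfies $d_zF[v_0]=0$ and $v_0\wedge z_*'=\rho_0$.

**Theorem 6.1.** *There are a compact interval $I$ centered at $s_0$ and constants $\sigma,C>0$ with the following property. For all small $\varepsilon>0$ there is a compact set $\mathcal C_\varepsilon\subset I$ with*
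$$|I\setminus\mathcal C_\varepsilon|\le C|\log\varepsilon|^{-4}$$
*such that, for each $s\in\mathcal C_\varepsilon$, equation (2.2) has a real reversible solution with $(\omega,c)$ rationally independent and*
$$\|z-z_*-\varepsilon v_0\|_{\sigma/2}\le C\varepsilon^{3/2},\qquad|\omega-\omega_*|+|c-c_*|+|\Omega-\Omega_*|\le C\varepsilon^{1/2}.$$
*This solution is a quasiperiodic patch with $\nu$ frequencies. If all $\lambda_j$, $j\in\mathbb J$, are real, it is linearly stable under $\mathtt M$-fold symmetric perturbations.*

### 6.2. The rescaled functional

The unknown is $x=(v,\mu_0,\dots,\mu_{\nu+1})$, with norm $|x|_\sigma=\|v\|_{\mathcal A^2_\sigma}+|\mu|$. Set
$$z=z_*+\varepsilon v,\qquad\Omega=\Omega_*+\varepsilon\mu_0,\qquad\omega=\omega_*+(\mu_1,\dots,\mu_\nu),\qquad c=c_*+\varepsilon\mu_{\nu+1}.$$
Let $\mathcal F(x)=\varepsilon^{-1}F(z,\omega,c,\Omega)$ and $x_0=(v_0,0)$. Define
$$g_0=iz,\qquad g_\alpha=\partial_{\varphi_\alpha}v\quad(1\le\alpha\le\nu),\qquad g_{\nu+1}=z',$$
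and $\chi_\alpha=g_\alpha\wedge z'$ for $0\le\alpha\le\nu$. Then

$$
d\mathcal F(x)[h,\hat\mu]=d_zF[h]+\sum_{\alpha=0}^{\nu+1}\hat\mu_\alpha g_\alpha. \tag{6.2}
$$

### 6.3. The linearized operator in the normal directions

Put $j_0=m$. Let $Y$ be the orthogonal complement of the functions $\sin j_\alpha\theta$, $0\le\alpha\le\nu$, and let $\Pi$ be the orthogonal projection onto $Y$. The space $Y$ is the sum of the lines $\mathbb C\mathbf e_j$, $j\in\mathcal N$, and of
$$Y_0=\operatorname{span}\{1,\cos j_0\theta,\dots,\cos j_\nu\theta\}.$$
We regard $Y_0$ as a single block with index $0$. It consists of even functions.

**Proposition 6.2.** *There are $\sigma,r_*,C>0$ such that the following holds for small $\varepsilon$, uniformly for $s\in\mathcal U$, $0\le\sigma'\le\sigma$ and complex $x$ with $|x-x_0|_{\sigma'}<r_*$. There is an invertible operator $T_x(\varphi)$ with $T_x\sin j_\alpha\theta=\chi_\alpha$ for $0\le\alpha\le\nu$, such that*

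$$
\mathcal L_x:=\Pi T_x^{-1}LT_x|_Y=\omega\cdot\partial_\varphi+i\operatorname{diag}_{j\in\mathcal N\cup\{0\}}\big(\lambda_j+j(c-c_*)\big)+R_x. \tag{6.3}
$$

*The maps $\mathcal F(x)\in\mathcal A_{\sigma'}$ and $T_x^{\pm1}-\mathrm{Id},\ R_x\in\mathcal K_{\sigma'}$ are holomorphic in $(s,x)$ and bounded by $C$. Moreover,*
$$\|\mathcal F(x_0)\|_\sigma+\|R_{x_0}\|_\sigma\le C\varepsilon .$$
*If $v$ is reversible, then $T_x$ commutes with $\mathcal S$ and $\mathcal L_x$ anticommutes with $\mathcal S$.*

*Proof.* We have $F(z_*,\omega,c_*,\Omega_*)=0$ for every $\omega$. By Lemma 2.1, $\mathcal F$ is therefore holomorphic in $(s,x,\varepsilon)$ up to $\varepsilon=0$. There it vanishes at $x_0$, since $d_zF[v_0]=0$. This gives the assertions about $\mathcal F$.

By Lemma 3.2, $\mathcal S$ has trace one on the generalized kernel of $A$, since it exchanges the other eigenfunctions in pairs. Thus this kernel has a holomorphic basis consisting of the odd function $\chi_0^*=iz_*\wedge z_*'$ and two real even functions $w_1,w_2$. By parity, $Aw_1,Aw_2\in\mathbb C\chi_0^*$. Define
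$$T\mathbf e_j=u_j\quad(j\in\mathcal N),\qquad T\mathbf e_{\pm j_\alpha}=e^{\mp i\varphi_\alpha}u_{\pm j_\alpha}\quad(1\le\alpha\le\nu),$$
$$T1=w_1,\qquad T\cos m\theta=w_2,\qquad T\sin m\theta=\chi_0^* .$$

After decreasing $\sigma$, (3.2) gives $T-\mathrm{Id}\in\mathcal K_\sigma$. The spectral projections of $A$ show that $T(0)$ is injective. Being a compact perturbation of the identity, it is invertible on $\mathcal A_\sigma$, and
$$T(0)^{-1}-\mathrm{Id}=-T(0)^{-1}(T(0)-\mathrm{Id})\in\mathcal K_\sigma .$$
Since $T(\varphi)$ differs from $T(0)$ by finitely many phase factors, $T^{-1}-\mathrm{Id}\in\mathcal K_\sigma$ as well.

For $\alpha\ge1$ we have $T\cos j_\alpha\theta=f_\alpha$ and $T\sin j_\alpha\theta=\partial_{\varphi_\alpha}f_\alpha$. The latter is the value of $\chi_\alpha$ at $(x,\varepsilon)=(x_0,0)$. Let $T_x=T$ on $Y$, and let $T_x\sin j_\alpha\theta=\chi_\alpha$. Then $\|T_x-T\|_{\sigma'}\le C(\varepsilon+r_*)$, so $T_x$ is invertible.

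Let $L^0=\mathcal D-\frac i2\operatorname{sgn}D_\theta$. By (2.3), $L=L^0+iW_z$, where the kernel of $W_z$ is a constant multiple of $\partial_\theta G_z$. Hence
$$T_x^{-1}LT_x=L^0+T_x^{-1}\big([L^0,T_x-\mathrm{Id}]+iW_zT_x\big).$$
The last term involves at most two derivatives of $v$, so it is holomorphic and bounded in $\mathcal K_{\sigma'}$. Also $\operatorname{diag}(\lambda_j-d_j)\in\mathcal K_\sigma$ for small $\sigma$, by (3.2). This proves (6.3) and the bound on $R_x$.

At $(x,\varepsilon)=(x_0,0)$ we have $R_x=0$, because
$$L_*u_j=i\lambda_ju_j,\qquad L_*f_\alpha=0,\qquad L_*w_1,\,L_*w_2\in\mathbb C\chi_0^* .$$
Thus $R_{x_0}=O(\varepsilon)$. The parity assertions follow from the definitions, since the $\chi_\alpha$ are odd. ∎

## 7. Newton iteration

### 7.1. The small divisors

Fix a compact interval $I\subset\mathcal U$ centered at $s_0$. Given $\omega$, $c$ and a sequence $(\Lambda_j)_{j\in\mathcal N\cup\{0\}}$ with $\Lambda_0=0$, the *divisors* are

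$$
\Delta=\omega\cdot l+pc\quad(p\in\mathtt M\mathbb Z),\qquad\qquad
\Delta=\omega\cdot l+\Lambda_j-\Lambda_k\quad(p:=j-k), \tag{7.1}
$$

with $(l,p)\ne0$. Their *sizes* are $|l|+|p|$ and $|l|+|j|+|k|$, respectively. We write $\Delta_*$ for the value at $(\omega_*,c_*,\lambda)$.

**Lemma 7.1.** *There are an integer $q\ge1$ and $\kappa>0$ such that every divisor satisfies*
$$\max_{0\le r\le q}|\partial_s^r\Delta_*(s)|\ge\kappa(|l|+|p|)\qquad\text{for all }s\in I .$$

*Proof.* The functions $\Delta_*/(|l|+|p|)$ are uniformly bounded on $\mathcal U$, because the $\lambda_j-jc_*$ are. If the lemma fails, Montel's theorem gives a sequence of them whose limit vanishes to infinite order at a point of $I$. That limit is identically zero.

If $|l|+|p|\to\infty$ along a subsequence, the limit is a nontrivial linear combination of $c_*$ and the components of $\omega_*$. This contradicts (H1). So we may assume that $(l,p)$ is constant.

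If one divisor occurs infinitely often, we contradict (H1) or (H2). Otherwise $|j|,|k|\to\infty$ with $j-k=p$. By (3.2), the limit is then a nonzero multiple of $\omega_*\cdot l+pc_*$, again contradicting (H1). ∎

### 7.2. The iterative step

Set $\tau=q(\nu+3)$ and
$$\delta_0=\varepsilon^{1/3},\quad\delta_{n+1}=\delta_n^{3/2},\quad N_n=|\log\delta_n|^4,\quad\sigma_n=\tfrac\sigma2(1+2^{-n}),\quad\mathtt r_n=N_n^{-\tau-2}.$$
Starting from $x_0$, $P_0=\mathrm{Id}$ and $b_{0,j}=0$, we construct points $x_n$, operators $P_n$ on $Y$, and frequencies
$$\Lambda_{n,j}=\lambda_j+j(c_n-c_*)+b_{n,j},\qquad b_{n,-j}=-b_{n,j}.$$

Let $I_0=I$ and $\mathcal O_0=\mathcal U$. Define $I_{n+1}$ as the set of $s\in I_n$ at which all divisors of $(\omega_n,c_n,\Lambda_n)$ of size at most $N_n$ have modulus at least $2N_n^{-\tau}$. Let $\mathcal O_{n+1}$ be the complex $\mathtt r_n$-neighborhood of $I_{n+1}$.

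**Proposition 7.2.** *If $\varepsilon$ is small, then for every $n$ these objects can be defined holomorphically on $\mathcal O_n$, with $x_n$ real and reversible and $P_n$ commuting with $\mathcal S$, so that*

$$
P_n^{-1}\mathcal L_{x_n}P_n=\omega_n\cdot\partial_\varphi+i\Lambda_n+E_n,\qquad\|E_n\|_{\sigma_n}\le\delta_n,\qquad\|\mathcal F(x_n)\|_{\sigma_n}\le\delta_n^2. \tag{7.2}
$$

*On $\mathcal O_{n+1}$,*

$$
|x_{n+1}-x_n|_{\sigma_{n+1}}\le\delta_n^{3/2},\qquad\|P_{n+1}-P_n\|_{\sigma_{n+1}}\le\delta_n^{1/2},\qquad\sup_j|b_{n+1,j}-b_{n,j}|\le\delta_n. \tag{7.3}
$$

*Proof.* Proposition 6.2 gives (7.2) for $n=0$. Assume that the construction has reached step $n$, and drop this index. By (7.3), $x$ stays close to $x_0$ and $P$ stays close to $\mathrm{Id}$.

We write $f\lesssim\delta^k$ if the norm of $f$ is at most $N^C\delta^k$, with $C$ independent of $n$ and $\varepsilon$. Whenever (2.1) is used, the width decreases by $d=(\sigma_n-\sigma_{n+1})/20$. This happens fewer than twenty times. For small $\varepsilon$ and any fixed $C$,
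$$d^{-1}\le N,\qquad e^{-Nd}\le\delta^4,\qquad N^C\le\delta^{-1/4}\qquad\text{for all }n .$$

Apply Cauchy's estimate in $s$ to the earlier increments in (7.3). Since $\sum_k\delta_k/\mathtt r_k\le1$, the divisors of size at most $N$ have derivative $O(N)$ on $\mathcal O_{n+1}$. They therefore have modulus at least $N^{-\tau}$ there.

**Step 1: Reduction of the operator.** The operator $E$ anticommutes with $\mathcal S$. As $Y_0$ consists of even functions, the averaged block $E_{00}(0)$ vanishes. Let $[E]=\operatorname{diag}(E_{jj}(0))$, whose entries are odd in $j$. Define
$$X_{jk}(l)=-\frac{E_{jk}(l)}{i(\omega\cdot l+\Lambda_j-\Lambda_k)}\qquad\text{if }(l,j-k)\ne0\text{ and }|l|+|j|+|k|\le N,$$
and let the other blocks be zero. Then $X\lesssim\delta$, and $X$ commutes with $\mathcal S$.

Put $P_+=P(\mathrm{Id}+X)$ and $\tilde\Lambda=\Lambda-i[E]$. A direct computation gives

$$
P_+^{-1}\mathcal L_xP_+=\omega\cdot\partial_\varphi+i\tilde\Lambda+\tilde E,\qquad
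\tilde E=(\mathrm{Id}+X)^{-1}\big(E_{>N}+EX-X[E]\big)\lesssim\delta^2. \tag{7.4}
$$

Since $|\tilde\Lambda_j-\Lambda_j|\le\delta$, the new divisors of size at most $N$ have modulus at least $N^{-\tau}/2$.

**Step 2: The normal correction.** Put $f=-\mathcal F(x)$ and
$$\mathsf f=P_+^{-1}\Pi T_x^{-1}(f\wedge z').$$
The function $\mathsf f$ is odd, so its $Y_0$-component has zero average in $\varphi$. Thus the equation
$$(\omega\cdot\partial_\varphi+i\tilde\Lambda)y=\mathsf f_{\le N}$$
has an even solution $y\lesssim\delta^2$. Let $\rho=T_xP_+y$. By (7.4),
$$\Pi T_x^{-1}(f\wedge z'-L\rho)=P_+(\mathsf f_{>N}-\tilde Ey)\lesssim\delta^4 .$$
The kernel of $\Pi T_x^{-1}$ is spanned by the $\chi_\alpha$. Hence there are even functions $q_\alpha(\varphi)\lesssim\delta^2$ such that

$$
f\wedge z'-L\rho-\sum_{\alpha=0}^\nu q_\alpha\chi_\alpha\lesssim\delta^4. \tag{7.5}
$$

The objects $f,z,L,\chi_\alpha$ are real, even if some $\lambda_j$ are not. We may therefore replace $\rho(s)$ by $\frac12(\rho(s)+\overline{\rho(\bar s)})$, and likewise $q_\alpha$. They become real, and (7.5) and the parities are preserved.

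**Step 3: The tangential correction.** Let
$$w=f-d_zF[\rho\mathbf n]-\sum_{\alpha=0}^\nu q_\alpha g_\alpha .$$
By (2.5) and (7.5), $w\wedge z'\lesssim\delta^4$. By (2.7), $w-q_{\nu+1}z'\lesssim\delta^4$, where $q_{\nu+1}=\mathbf n\wedge w\lesssim\delta^2$ is a real even function of $(\varphi,\theta)$.

For $0\le\alpha\le\nu+1$, let $\hat\mu_\alpha$ be the average of $q_\alpha$, and solve
$$\mathcal D\beta_\alpha+\hat\mu_\alpha=(q_\alpha)_{\le N}.$$
This uses the first family of divisors in (7.1). The solutions $\beta_\alpha\lesssim\delta^2$ with zero average are real and odd. They depend only on $\varphi$ when $\alpha\le\nu$. Put
$$h=\rho\mathbf n+\sum_{\alpha=0}^{\nu+1}\beta_\alpha g_\alpha,\qquad x_+=x+(h,\hat\mu).$$
Then $x_+$ is real and reversible, and $x_+-x\lesssim\delta^2$.

By (2.6), each difference $d_zF[\beta_\alpha g_\alpha]-(\mathcal D\beta_\alpha)g_\alpha$ is the product of $\beta_\alpha$ with one of $\varepsilon i\mathcal F$, $\partial_{\varphi_\alpha}\mathcal F$ or $\varepsilon\mathcal F'$. So it is $\lesssim\delta^4$. Now (6.2) gives $d\mathcal F(x)[h,\hat\mu]-f\lesssim\delta^4$. Taylor's formula yields
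$$\mathcal F(x_+)\lesssim\delta^4 .$$

**Step 4: The operator at the new point.** Let $\hat\omega=\omega_+-\omega$, $\hat c=c_+-c$ and $\mathsf J=\operatorname{diag}(j)$. Set $\Lambda_+=\tilde\Lambda+\hat c\,\mathsf J$, so that $b_{+,j}=b_j-iE_{jj}(0)$. By (6.3) and (7.4), the new remainder is
$$E_+=\tilde E+P_+^{-1}\Big(\big[\hat\omega\cdot\partial_\varphi+i\hat c\,\mathsf J,\ P_+-\mathrm{Id}\big]+(R_{x_+}-R_x)P_+\Big)\lesssim\delta^2 .$$
Here we used (2.1) for the commutator and Cauchy's estimate for $R_x$. Since $N^C\le\delta^{-1/4}$, all bounds in (7.2) and (7.3) follow. ∎

### 7.3. Measure of the parameter set

**Lemma 7.3.** *The set $\mathcal C_\varepsilon=\bigcap_nI_n$ satisfies $|I\setminus\mathcal C_\varepsilon|\le C|\log\varepsilon|^{-4}$.*

*Proof.* At step $n$, the increments of $\omega$, $c$ and $b_j$ are holomorphic on $\mathcal O_{n+1}$ and bounded by $\delta_n$. Multiply them by a cutoff that equals one on $I_{n+1}$, is supported within distance $\mathtt r_n/2$ of it, and has $r$-th derivative $O(\mathtt r_n^{-r})$. The products have $C^{q+1}(I)$ norm at most $C\delta_n\mathtt r_n^{-q-1}\le\delta_n^{1/2}$.

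Consequently, each divisor at step $n$ agrees on $I_n$ with a function $\Delta$ on $I$ such that
$$\|\Delta-\Delta_*\|_{C^{q+1}(I)}\le C\delta_0^{1/2}(|l|+|p|).$$
The functions $g=\Delta/(|l|+|p|)$ are thus uniformly bounded in $C^{q+1}(I)$. By Lemma 7.1, they satisfy $\max_{r\le q}|g^{(r)}|\ge\kappa/2$ everywhere.

Split $I$ into a bounded number of intervals, on each of which the real or imaginary part of one $g^{(r)}$ has modulus at least $\kappa/8$. The elementary sublevel estimate for real functions (see [19, §17]) gives
$$|\{s\in I:|g(s)|<t\}|\le Ct^{1/q}\qquad\text{for small }t .$$
There are at most $CN_n^{\nu+2}$ divisors of size at most $N_n$. Hence
$$|I_n\setminus I_{n+1}|\le CN_n^{\nu+2-\tau/q}=CN_n^{-1}.$$
Summing over $n$ proves the lemma. ∎

## 8. Proof of Theorems 6.1 and 1.3

*Proof of Theorem 6.1.* Let $s\in\mathcal C_\varepsilon$. By Proposition 7.2, $x_n$ converges to a real reversible zero $x$ of $\mathcal F$, with
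$$|x-x_0|_{\sigma/2}\le2\delta_0^{3/2}=2\varepsilon^{1/2}.$$
This gives the stated estimates. For small $\varepsilon$ the curves $z(\varphi,\cdot)$ are embedded. They bound domains $\mathsf D(\varphi)$, and $e^{i\Omega t}\mathsf D(\omega t)$ is a vortex patch.

If $(l,p)\ne0$, $p\in\mathtt M\mathbb Z$ and $N_n\ge|l|+|p|$, then
$$|\omega\cdot l+pc|\ge2N_n^{-\tau}-CN_n\delta_n>0 .$$
So $(\omega,c)$ is rationally independent.

For $t$ in a fixed bounded interval, write $e^{i\varepsilon t}\partial\mathsf D(\varphi)$ as a normal graph $z_*+\varepsilon\varrho\,\mathbf n_*$, where $\mathbf n_*$ is the normal vector of $z_*$. Then

$$
\varrho=t\chi_0^*+\sum_{\alpha=1}^\nu f_\alpha(\varphi)+O(\varepsilon^{1/2})\qquad\text{in }C^1\text{ with respect to }(t,\varphi,\theta). \tag{8.1}
$$

The functions $\chi_0^*$ and $u_{\pm j_\alpha}$ are linearly independent. So the main term, as a function of $(t,\varphi)$, is an embedding. The same then holds for $\varrho$ when $\varepsilon$ is small. This verifies Definition 1.2.

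Suppose finally that all $\lambda_j$ are real. Then $T_{x_n}$ and $-i\mathcal L_{x_n}$ have real matrices in the Fourier basis. Steps 1 and 4 preserve this property for $P_n$ and $-iE_n$. Hence the limiting frequencies $\Lambda_{\infty,j}$ are real.

At the solution, Lemma 2.2 gives $L\chi_\alpha=0$. Let $\rho(t)$ solve the linearized equation
$$\partial_t\rho+c\rho'-\partial_\theta K_{z(\omega t)}\rho=0 .$$
Then $y(t)=(P_\infty^{-1}\Pi T_x^{-1})(\omega t)\rho(t)$ satisfies $\dot y+i\Lambda_\infty y=0$. All Sobolev norms of $y$ are constant. Therefore $\rho$ is bounded modulo the span of $\chi_0,\dots,\chi_\nu$. ∎

*Proof of Theorem 1.3.* There are countably many admissible pairs $(\mathtt M,S)$. Cover the regular points by countably many neighborhoods as in Proposition 5.1. In each of them, the set where all $\lambda_j$, $j\in S$, are real is covered, up to a countable set, by countably many intervals $I$ from Theorem 6.1.

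Since $\sum_k|I\setminus\mathcal C_{2^{-k}}|<\infty$, the Borel–Cantelli lemma shows that almost every $s\in I$ belongs to $\mathcal C_{2^{-k}}$ for all large $k$. The corresponding patches converge to $D_s$. By Lemma 3.2, all but finitely many $\lambda_j$ are real, so every $\nu$ occurs. The choice (S1) proves (1).

For (2), use (S2) with large sites and $j_1\equiv1\bmod m(m-1)$. Then $u_{j_1}$ has Fourier support in $1+m\mathbb Z$. Suppose that $e^{i\gamma}\mathsf D(\varphi)=\mathsf D(\varphi)$. By Theorem 1.1(2), $\gamma=2\pi k/m+\varepsilon t$ with $k\in\mathbb Z$ and $t=O(1)$. Comparing the components along $u_{j_1}$ in (8.1) gives
$$e^{2\pi ik/m}=1+O(\varepsilon^{1/2}).$$
So $m$ divides $k$. The injectivity of $(t,\varphi)\mapsto\varrho$ then gives $t=0$, and the rotation is trivial.

For small $s$, all eigenvalues are real by Proposition 4.1. Statement (3) follows from the last assertion of Theorem 6.1. ∎
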